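\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pu}{\mathbb{P}^1}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\sm}{\mathcal{S}}
\DeclareMathOperator{\crit}{Crit}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem*{problem}{Problem}

\title[Independence of Poincaré functions]{When are Poincaré functions algebraically independent?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Ax--Lindemann--Weierstrass theorem, with derivatives, for the Poincaré functions of arbitrary non-integrable rational maps. Evaluated at algebraic functions, they and all their derivatives are algebraically independent, unless two of them are tied by a monomial change of variable and an algebraic correspondence. This contains a classical theorem of Ritt and extends work of Pakovich on pairs of functions. The proof combines the local rigidity of the measure of maximal entropy with a count of zeros and poles in islands.
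\end{abstract}

\maketitle

\section{Introduction}

The algebraic relations between exponentials of algebraic functions have been understood since the work of Ax~\cite{ax}. This Ax--Lindemann--Weierstrass theorem has counterparts for elliptic functions~\cite{bk} and, derivatives included, for the modular function~\cite{pila}. Such statements are a basic tool in problems of unlikely intersections.

The exponential and the Weierstrass function linearize monomial and Lattès maps. Every rational map has linearizing functions of the same kind, and we treat the corresponding problem for them: which algebraic and differential relations hold between linearizing functions evaluated at algebraic functions?

Let $f$ be a rational map of degree at least $2$, and $p$ a repelling point of period $q$ and multiplier $\lambda$. A \emph{Poincaré function} at $p$ is a meromorphic function $\psi$ on $\cc$, injective near $0$, with $\psi(0)=p$ and $\psi(\lambda x)=f^q(\psi(x))$. The map $f$ is \emph{integrable} if it is conjugate to a monomial, to a Chebyshev polynomial up to sign, or to a Lattès map. Its Poincaré functions are then exponential, trigonometric or elliptic, and are covered by~\cite{ax,bk}.

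Given Poincaré functions $\psi_1,\psi_2$ and non-constant functions $x_1,x_2$, we say that $(\psi_1,x_1)$ and $(\psi_2,x_2)$ are \emph{related} if both of the following hold:
\begin{itemize}
\item $x_1^a=cx_2^b$ for some positive integers $a,b$ and some $c\in\cc^*$;
\item $\psi_1(x_1)$ and $\psi_2(x_2)$ are algebraically dependent over $\cc$.
\end{itemize}
This is an equivalence relation. For instance $(\psi,x)$ is related to $(\psi,\lambda x)$.

\begin{theo}\label{thm:main}
Let $\psi_1,\dots,\psi_n$ be Poincaré functions of non-integrable rational maps, and let $x_1,\dots,x_n$ be non-constant rational functions on an irreducible complex algebraic variety $X$. Assume that no two of the pairs $(\psi_j,x_j)$ are related. Then the functions
\[\psi_j^{(l)}(x_j),\qquad 1\le j\le n,\quad l\ge0,\]
are algebraically independent over $\cc(X)$.
\end{theo}

Thus every relation is explained by two functions at a time. Nothing is assumed on the degrees, the multipliers or the critical orbits. As an example, the translates $\psi(z+a)$, $a\in\cc$, and their derivatives are algebraically independent over $\cc(z)$, so $\psi$ satisfies no algebraic differential-difference equation.

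The case $n=1$, $x_1=z$ is Ritt's hypertranscendence theorem~\cite{ritt}; see also \cite{bb,casale,dvf}. Pakovich~\cite{pakovich} treated two functions with monomial arguments and without derivatives. He showed that a relation then comes from a rational map that is semiconjugate to iterates of both maps, which describes the related pairs. When a single dilation acts on all the functions by iterates of the maps, one can also appeal to the theory of invariant varieties of split maps~\cite{ms}. For Böttcher coordinates, the analogous questions were recently studied by Saleh~\cite{saleh} and Saleh--Yap~\cite{saleh-yap}. We know of no earlier result on Poincaré functions that allows general algebraic arguments.

Theorem~\ref{thm:main} has the following geometric form. Put $\Psi=(\psi_1,\dots,\psi_n)\colon\cc^n\to(\pu)^n$.

\begin{theo}\label{thm:geom}
Let $X\subset\cc^n$ be an irreducible algebraic subvariety on which no coordinate $x_j$ is constant. Then the Zariski closure of $\Psi(X)$ is a product of curves, one for each class of related pairs $(\psi_j,x_j)$. Its dimension equals $\dim X$ if and only if $X$ is the product of the monomial curves to which it projects in these classes.
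\end{theo}

Our starting point is an idea of Dujardin, Favre and Gauthier~\cite{dfg}. They study a pair of linearizing functions through the islands lying over a fixed disk. On many islands the entire curve has bounded area, and a theorem of Levin~\cite{levin} leaves only finitely many possibilities for the transition maps, which forces algebraicity.

We use this mechanism in the contrapositive. After some preliminaries in Section~\ref{sec:islands}, we show in Section~\ref{sec:singular} that maximal entropy measures are mutually singular unless they are algebraically related. So on a typical island of one function, the unrelated functions are almost constant. A relation should then degenerate to a differential equation for a limit function, and Section~\ref{sec:leaf} excludes such equations.

The obstacle is that a polynomial in almost constant functions may still oscillate, because of cancellations. In Section~\ref{sec:proof} we rule this out by a conservation law. By the first main theorem, a polynomial in the Schwarzian derivatives has essentially no more zeros than poles. We show that it already has that many zeros in the islands of the functions it involves, so none are left to produce oscillations elsewhere.

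We do not obtain the full Ax--Schanuel statement, since the count takes place near a puncture of an algebraic curve.

\begin{problem}
Let $x_1,\dots,x_n$ be non-constant holomorphic germs of one variable, with no two $(\psi_j,x_j)$ related. Does the field generated by the $x_j$ and the $\psi_j(x_j)$ have transcendence degree at least $n+1$?
\end{problem}

\section{Islands and leaves}\label{sec:islands}

\subsection{Notation and conventions}
From now on all rational maps are non-integrable. Passing to iterates, we attach Poincaré functions to fixed points. We write $d$, $J$ and $\mu=\mu_f$ for the degree, the Julia set and the maximal entropy measure of $f$. Norms of derivatives are spherical. The ramification divisor $\crit(h)$ and the divisor $\dv h$ (zeros minus poles) are viewed as measures, and $Sh$ is the Schwarzian derivative.

Recall that $f^*\mu=d\mu$, that $\mu$ is mixing, and that its Lyapunov exponent $\chi$ is positive. Its potentials are Hölder continuous, so $\mu(D(z,s))\lesssim s^\alpha$ for some $\alpha>0$. Preimages of non-exceptional points equidistribute towards $\mu$ \cite{lyubich}. Since $\crit(f^n)=\sum_{k<n}(f^k)^*\crit(f)$, there is a constant $b=b(f)$ such that
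\begin{equation}\label{eq:crit}
d^{-n}\crit(f^n)\longrightarrow b\mu\quad\text{outside the exceptional set.}
\end{equation}
We also use that $(\log\norm{(f^n)'}-n\chi)/\sqrt n$ converges in law under $\mu$ to a Gaussian variable~\cite{puz}, whose variance is positive because $f$ is not integrable~\cite{zdunik}.

\subsection{Local symmetries}
A \emph{symmetry} from $f$ to $g$ is a non-constant holomorphic map $\sigma$, defined on a connected open set meeting $J_f$, such that $\sigma^*\mu_g=c\mu_f$ for some $c>0$.

\begin{thm}[Levin~\cite{levin}; see {\cite[\S2.2]{dfg}}]\label{thm:levin}
If symmetries from $f$ to $f$, defined on a fixed domain, converge to the identity, then they are eventually equal to it.
\end{thm}

\begin{thm}[{\cite[Theorem 1]{dfg}}]\label{thm:dfg}
If a symmetry from $f$ to $g$ sends a repelling periodic point to a preperiodic point, then its graph lies in an irreducible algebraic curve which is preperiodic under $(f^a,g^{a'})$ for some $a,a'\geq1$.
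\end{thm}

On the normalization of such a curve the pullbacks of $\mu_f$ and $\mu_g$ are proportional. Indeed, both come from the maximal entropy measure of the self-map induced on a periodic image of the curve. The next lemma is a variant of \cite[Lemma 2.3]{dfg}.

\begin{lem}\label{lem:normal}
Let $\sigma_n\colon U\to\pu$ be holomorphic, with $U$ connected. If $\sigma_n^*\mu_g$ converges weakly to a non-zero atomless measure $m$, then a subsequence converges to a non-constant map $\sigma$ with $\sigma^*\mu_g=m$.
\end{lem}

\begin{proof}
If the family were not normal, Zalcman's lemma would give disks shrinking to a point whose images cover a fixed disk of positive $\mu_g$-measure. Then $m$ would have an atom. As $\mu_g$ has continuous potentials, $\sigma^*\mu_g$ depends continuously on $\sigma$, and it vanishes when $\sigma$ is constant.
\end{proof}

\subsection{Islands}
A \emph{chart} is a pair $B\Subset B^+$ of simply connected domains of $\cc$, with a base point $z_*\in B\cap J$. A \emph{branch} of depth $n$ is a univalent inverse branch $\varphi$ of $f^n$ on $B^+$. Its \emph{island} is $\varphi(B)$, its \emph{weight} is $d^{-n}$, and its \emph{size} is $\abs\varphi=\norm{\varphi'(z_*)}$. By Koebe's theorem $\norm{\varphi'}\asymp\abs\varphi$ on $B$. Since $B$ meets $J$, sizes tend to $0$ uniformly as the depth grows (the shrinking lemma, see~\cite{lm}).

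A \emph{past} is a sequence $(z_n)_{n\ge0}$ with $f(z_{n+1})=z_n$. Pasts carry the stationary ergodic measure $\hat\mu$, for which $z_0$ has law $\mu$ and $z_{n+1}$ is a uniformly chosen preimage of $z_n$. A time $k$ is \emph{regular} if $z_k\in B$ and, for every $n$, some branch of depth $n$ sends $z_k$ to $z_{k+n}$. The weights define a measure $\mathbf P_B$ on infinite sequences of compatible branches.

Suppose that $B^+$ contains no critical value of $f^l$. At each later depth, at most $2d-2$ of the disjoint sets $\varphi(B^+)$ contain a critical value of $f$. Hence $\mathbf P_B$ has mass at least $1-2d^{1-l}$. We only use charts with $\mathbf P_B\neq0$, such as small disks centered at a point of $J$ which is not postcritical.

Remove from $\pu$ a thin neighborhood of an arc of measure zero through $\infty$ and the critical values of $f^l$, with $l$ large. For every $\e>0$ this gives an \emph{$\e$-chart}: a chart with a function $\theta\in C^\infty_c(B)$, $0\le\theta\le1$, such that with probability at least $1-\e$ the time $0$ is regular and $\theta(z_0)=1$.

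\begin{lem}\label{lem:islands}
\begin{enumerate}
\item For every $A>1$, the islands with $s\le\abs\varphi\le As$ cover each point a number of times which is bounded independently of $s$. In particular their total weight is bounded.
\item If $V$ is an open set meeting $J$, there is $C$ such that for all small $s$, the branches with $s/C\le\abs\varphi\le s$ and $\varphi(B)\subset V$ have total weight at least $1/C$.
\item For every $\e>0$ there are a chart and a constant $C$ with the following property. Let $\beta(\ell)$ be the $\mu$-measure of the set of points lying in no island with $C^{-1}\le e^{\ell}\abs\varphi\le C$. Then $\limsup_{L\to\infty}\frac1L\int_0^L\beta(\ell)\,d\ell\le\e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Islands of equal depth are disjoint. If the islands of $\varphi$ and $\tilde\varphi$ meet and their depths are $n<\tilde n$, then $f^n\circ\tilde\varphi$ is a branch of depth $\tilde n-n$ and of size $\asymp\abs{\tilde\varphi}/\abs\varphi$. By the shrinking lemma $\tilde n-n$ is bounded.

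(2) Let $\Lambda=\max\norm{f'}$, and let $V_0\Subset V$ be an open set meeting $J$. Some iterate $f^q$ maps $V_0$ over $J$. So a past starting anywhere in $J$ avoids $V_0$ for $j$ steps with probability at most $(1-d^{-q})^{\lfloor j/q\rfloor}$.

Follow a $\mathbf P_B$-random sequence $(\varphi_n)$, and stop at the first time $T$ for which $\abs{\varphi_T}\le s$ and $\varphi_T(z_*)\in V_0$. This time is almost surely finite. We have $\abs{\varphi_{n+1}}\ge\abs{\varphi_n}/\Lambda$. Suppose that $\abs{\varphi_T}<s\Lambda^{-j-1}$, and let $n<T$ be the last time with $\abs{\varphi_n}>s$. Then $\abs{\varphi_n}\le\Lambda s$, and the next $j$ steps avoid $V_0$. By (1) this event has measure $O((1-d^{-q})^{j/q})$, uniformly in $s$. It remains to fix $j$ large.

(3) Take an $\e'$-chart and extend a typical past to a bi-infinite orbit through $z=z_0$. The times $n\geq 0$ for which the past of $f^n(z)$ is regular at time $0$ have density at least $1-\e'$. At such a time, $z$ lies in an island of size $\asymp e^{-S_n}$, where $S_n=\log\norm{(f^n)'(z)}\sim n\chi$.

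Let $n(\ell)$ be the first $n$ with $S_n\ge\ell$. Then $S_{n(\ell)}\le\ell+\log\Lambda$, and each $n$ serves a set of levels $\ell$ of length at most $\log\Lambda$. So the levels for which $n(\ell)$ is not one of the above times have upper density at most $\e'\log\Lambda/\chi$. Now integrate over $z$.
\end{proof}

\subsection{Leaves}\label{subs:leaves}
Almost every past has a positive density of regular times. If $k$ and $k+n$ are regular and $n$ is large, the branch from $z_k$ to $z_{k+n}$ has a tiny island, on which all further branches are almost affine by Koebe's theorem. After affine normalization these branches therefore converge to a univalent map $G_k\colon B^+\to\cc$. This is the affine structure of Lyubich and Minsky~\cite[\S4]{lm}.

The inverses of the $G_k$ extend to meromorphic functions $u_k(\xi)$ on $\cc$, defined for all $k\geq0$, with
\[f\circ u_{k+1}=u_k,\qquad u_k(0)=z_k,\qquad \norm{u_0'(0)}=1.\]
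They are unique up to a rotation of $\xi$, and we call $(u_k)$ the \emph{leaf} of the past. At a regular time, $u_k\circ G_k=\id$ and $u_0\circ G_k=f^k$. Up to an affine map, $G_k$ depends only on the sequence of branches issued from $z_k$.

On $B$ we have $\abs{G_k'}\asymp K_k:=\norm{(f^k)'(z_k)}$, and $\log K_k\sim k\chi$. So $u_0$ has spherical area $O(d^k)$ on a disk of radius $\asymp K_k$ about $0$. Hence $u_0$ has finite order.

\section{Mutual singularity of maximal entropy measures}\label{sec:singular}

The next proposition weakens the hypotheses of Theorem~\ref{thm:dfg}. The assumption on the periodic point was first removed by Ji and Xie~\cite{ji-xie}, who also considered equivalent measures.

\begin{prop}\label{prop:singular}
Let $\sigma$ be univalent on a connected open set. If $\sigma^*\mu_g$ and $\mu_f$ are not mutually singular, then $\sigma$ is a symmetry, and its graph lies in an algebraic curve on which the pullbacks of $\mu_f$ and $\mu_g$ are proportional.
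\end{prop}

We first need a stable form of Levin's theorem. Let $B$ be a chart which is a round disk centered on $J$. Write $\err(\tau)$ for the total variation of $\tau^*\mu-\mu$ on $B$.

\begin{lem}\label{lem:stable}
If $\tau_n\to\id$ uniformly on $B$ and $\err(\tau_n)\to0$, then $\tau_n=\id$ for large $n$.
\end{lem}

\begin{proof}
Suppose that $\tau=\tau_n\neq\id$ along a subsequence, and let $v=\tau-\id$. Let $V$ be the disk concentric with $B$ of half the radius. Consider a branch $\varphi$ with $\varphi(B)\subset V$ whose size is large compared with $\sup_V\abs v$. Then $\tau^\varphi=\varphi^{-1}\circ\tau\circ\varphi$ is defined on $B$, and the weight of $\varphi$ times $\err(\tau^\varphi)$ is the variation of $\tau^*\mu-\mu$ on $\varphi(B)$. By Lemma~\ref{lem:islands}(1) and (2), at each such scale $s$ there is a set of branches, of total weight bounded below, with $\err(\tau^\varphi)\lesssim\err(\tau)$.

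\smallskip\noindent{\bf Step 1:} making the displacement almost constant.
Let $\delta=\sup_V\abs v$ and $s=\delta^{1/2}$. By the Poisson--Jensen formula, $v$ has $O(\abs{\log\delta})$ zeros in a fixed neighborhood of $\overline V$. Moreover $\abs{v'/v}\lesssim s^{-1/2}\abs{\log\delta}$ at the points of $V$ which are at distance at least $s^{1/2}$ from these zeros.

The $2s^{1/2}$-neighborhood of the zeros has measure $O(s^{\alpha/2}\abs{\log\delta})=o(1)$. So one of our branches of size $\asymp s$ has its island at distance at least $s^{1/2}$ from the zeros. On this island $v$ is constant up to a factor $1+o(1)$, and $\abs v\le\delta=o(s)$. Replacing $\tau$ by $\tau^\varphi$, we may assume that $\abs v\asymp\delta$ on $B$, with uniform constants and a new $\delta\to0$.

\smallskip\noindent{\bf Step 2:} making it visible.
Fix a large number $A$ and conjugate again, at the scale $s=A\delta$. The new maps satisfy $\abs{\tau^\varphi-\id}\asymp1/A$ on $B$ and $\err(\tau^\varphi)\to0$. Any limit is a symmetry at distance $\asymp1/A$ from the identity. As $A$ is arbitrary, this contradicts Theorem~\ref{thm:levin}.
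\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:singular}]
Write $\mu=\mu_f$. By the differentiation theorem, for $z$ in a set of positive $\mu$-measure there is $c>0$ such that
\[\abs{\sigma^*\mu_g-c\mu}(D(z,s))=o(\mu(D(z,s)))\quad\text{as }s\to0.\]
Take a chart made of concentric disks, with $B$ much smaller than $B^+$. By ergodicity, we may choose $z$ in islands $\varphi_n(B)$ of arbitrarily large depth $n$. By Koebe's theorem some disk centered at $z$ contains $\varphi_n(B)$ and is contained in $\varphi_n(B^+)$. So the variation of $\sigma^*\mu_g-c\mu$ on $\varphi_n(B)$ is $o(d_f^{-n})$.

Choose $k_n$ with $d_g^{k_n}\asymp d_f^n$, and put $\sigma_n=g^{k_n}\circ\sigma\circ\varphi_n$. Along a subsequence, $\sigma_n^*\mu_g$ converges in total variation on $B$ to a positive multiple of $\mu$. By Lemma~\ref{lem:normal} we may assume that $\sigma_n$ converges to a symmetry $\sigma_\infty$. On a smaller disk centered on $J$, where $\sigma_\infty$ is injective, Lemma~\ref{lem:stable} applies to $\sigma_\infty^{-1}\circ\sigma_n$. Hence $\sigma_n=\sigma_\infty$ for large $n$, and $\sigma$ is a symmetry on some open set meeting $J_f$.

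Pick a repelling periodic point $p$ in this open set, and repeat the construction with the inverse branches fixing $p$. The maps $\sigma_n$ are now symmetries. By Lemma~\ref{lem:normal} and Theorem~\ref{thm:levin}, two of them with different $k_n$ coincide. Evaluating at $p$ shows that $\sigma(p)$ is preperiodic. We conclude by Theorem~\ref{thm:dfg} and analytic continuation.
\end{proof}

\section{Differential polynomials on a typical leaf}\label{sec:leaf}

\subsection{Generic jets}
To a sequence of branches over a chart we attach the nonlinearity $N=G''/G'$ of the limit map $G$ of \S\ref{subs:leaves}. A local biholomorphism $\varphi$ acts by
\[\varphi^*N=(N\circ\varphi)\varphi'+\varphi''/\varphi',\]
hence by invertible affine maps on the jets $j^LN=(N,\dots,N^{(L)})$. The second half of the next proof is a form of Lie's classification of pseudogroups of the line, which is used in a similar way in~\cite{casale}.

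\begin{lem}\label{lem:jets}
For every $L$ and Lebesgue almost every $z\in B^+$, the law of $j^LN(z)$ under $\mathbf P_B$ gives no mass to algebraic hypersurfaces.
\end{lem}

\begin{proof}
Fix a degree $D$, and let $P_1,\dots,P_h$ be the monomials of degree at most $D$. Given $N_1,\dots,N_h$, consider the holomorphic function $\Delta(z)=\det\big(P_a(j^LN_{a'}(z))\big)$. By Fubini's theorem it suffices to show that $\Delta\not\equiv0$ for almost every $h$-tuple.

\smallskip\noindent{\bf Step 1:} a zero-one law.
For $z\in J$, let $\pi(z)$ be the supremum, over hypersurfaces of degree at most $D$, of the probability that a random past of $z$ has $j^LN(z)$ in the hypersurface. Conditioning on $z_1$ gives
\[\pi(z)\le d^{-1}\sum_{f(z')=z}\pi(z').\]
Both sides have the same integral, so equality holds almost everywhere, and $\pi$ is constant by mixing.

If a hypersurface has positive probability, then its conditional probability given $z_n$ tends to $1$ on that event, and it is at most $\pi(z_n)$. Therefore $\pi=0$ or $\pi=1$.

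If $\pi=0$, then $h$ independent jets at a $\mu$-typical point are in general position, and we are done. If $\pi=1$, then for every chart and almost every $h$-tuple, $\Delta$ vanishes $\mu$-almost everywhere, hence identically. We now exclude this case.

\smallskip\noindent{\bf Step 2:} there is no common differential equation.
Choose a repelling periodic point which is not postcritical, and pass to an iterate fixing it. Let $\psi$ be its Poincaré function, $\lambda$ its multiplier and $w$ the linearizing coordinate. Take for $B^+$ a small disk in $w$. There are two branches mapping $B^+$ into itself: $\varphi_0(w)=w/\lambda$, and a branch $\varphi_1$, of some depth $n$, with $\varphi_1(0)\neq0$.

The support $\mathcal N$ of the law of $N$ is stable under $\varphi_0^*$ and $\varphi_1^*$. Let $I$ be the space of polynomials of degree at most $D$ in $j^LN$, with meromorphic coefficients, which vanish on $\mathcal N$. Since $\Delta\equiv0$ on $\mathcal N^h$, we have $I\ne0$. The dimension of $I$ is the corank of a matrix of holomorphic functions, so it is the same on every subdisk. It follows that $I$ is invariant under $\varphi_0$ and $\varphi_1$.

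Let $\mathfrak g$ be the Lie algebra of germs at $0$ of holomorphic vector fields preserving $I$. It is defined by linear differential equations with coefficients meromorphic on $B^+$. These equations are not all trivial. Otherwise the zero set of $I$ over a generic point, which is non-empty and proper, would be invariant under a transitive group. So $\mathfrak g$ is finite dimensional.

The map $\varphi_0$ acts diagonally on the monomials $P_a$. Hence the coefficients of the reduced echelon basis of $I$ are monomials in $w$ of the appropriate degrees, and $I$ is invariant under all dilations. Thus $w\partial_w\in\mathfrak g$, and $\mathfrak g$ is spanned by fields $w^k\partial_w$.

Now $\mathfrak g$ contains $\varphi_1^*(w\partial_w)=(\varphi_1/\varphi_1')\partial_w$, which does not vanish at $0$. So it contains $\partial_w$, and then also $(1/\varphi_1')\partial_w$. Together with $\partial_w$, a field $w^k\partial_w$ with $k\ge3$ would generate an infinite dimensional algebra. Hence $1/\varphi_1'$ and $\varphi_1/\varphi_1'$ are polynomials of degree at most $2$, and $\varphi_1$ is a Möbius map.

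We have $\psi\circ(\lambda^n\varphi_1)=\psi$, and $\psi$ is transcendental. So $\lambda^n\varphi_1(w)=aw+c$ with $c\ne0$. The functional equation gives $\psi(aw+\lambda c)=\psi(w)$ as well, so $\psi$ has the period $(\lambda-1)c$. Then $\psi^*\mu$ is invariant under the translations by $(\lambda-1)c\lambda^{-k}$ for all $k\geq0$. This contradicts Theorem~\ref{thm:levin}.
\end{proof}

\subsection{Zeros balance poles}
Let $(u_k)$ be the leaf of a random past, and put $\Sigma=Su_0$. We give $\Sigma^{(l)}$ the weight $l+2$. Fix finitely many distinct monomials $P_\beta$ in $\Sigma,\Sigma',\dots$, and consider
\begin{equation}\label{eq:E}
E(\xi)=\sum_\beta b_\beta e^{a_\beta\xi}P_\beta(\Sigma).
\end{equation}
Here $a_\beta,b_\beta$ are complex random variables, which may depend on the past in any way, and the $b_\beta$ are not all zero. The proof of the next result uses Wronskians as in Cartan's second main theorem.

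\begin{prop}\label{prop:leaf}
Almost surely $E\not\equiv0$. Moreover, for every chart, every $\theta\in C^\infty_c(B)$ with $\theta\ge0$ and every $\e>0$, the probability that $k$ is regular and
\[\int_{G_k(B)}\theta\circ u_k\;\dv E<-\e d^k\]
tends to $0$ as $k\to\infty$.
\end{prop}

\begin{proof}
All estimates are made on the event that $k$ is regular, and hold in probability. Write $G=G_k$ and $[h]=\int_B\log^+\abs{h\circ G}$, where the integral is with respect to area. If $h\not\equiv0$ has finite order, the lemma on the logarithmic derivative gives $[h^{(l)}/h]=O(\log K_k)=O(k)$. In particular $[\Sigma^{(l)}]=O(k)$.

\smallskip\noindent{\bf Step 1:} $[1/W(\Sigma)]=o(d^k)$ for a fixed non-zero isobaric polynomial $W$.
Put $Y_l=(\Sigma^{(l)}\circ G)\,G'^{\,l+2}$. From $u_0\circ G=f^k$ we get
\[Y_0=Sf^k-N'+N^2/2,\qquad Y_{l+1}=Y_l'-(l+2)NY_l.\]
Since $W$ is isobaric and $\log\abs{G'}=O(k)$, it is enough to estimate $Q_k=W(Y_0,\dots,Y_L)$.

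At a point $z$, $Q_k$ is a polynomial of bounded degree in $j^{L+1}N(z)$. Its coefficients are polynomials in the jet $\mathbf a_k(z)$ of $Sf^k$. The substitution $j^{L+1}N\mapsto(N,Y_0,\dots,Y_L)$ is triangular, and its inverse is polynomial in $\mathbf a_k(z)$. So the norm of our polynomial is at least $c(1+\abs{\mathbf a_k(z)})^{-C}$. The function $(f^k)''/(f^k)'$ is a sum of $O(d^k)$ terms $\pm1/(z-z')$. Hence $\log(1+\abs{\mathbf a_k})$ is $O(k)$ in $L^1_{\rm loc}$, and so is $\log^+\abs{Q_k}$.

For each $k$, the law of $N$ is proportional to $\mathbf P_B$. By Lemma~\ref{lem:jets} and compactness, for almost every $z$,
\[\sup_{\norm Q=1}\mathbf P_B\big(\abs{Q(j^{L+1}N(z))}\le\eta\big)\longrightarrow0\quad\text{as }\eta\to0,\]
where $Q$ ranges over the polynomials of a given degree. Therefore $d^{-k}\log\abs{Q_k}$ tends to $0$ in measure on $B^+$.

Now $Q_k$ has $O(d^k)$ poles. After adding the potential of its poles, $d^{-k}\log\abs{Q_k}$ becomes subharmonic. The compactness theorem for subharmonic functions then upgrades the convergence to $L^1_{\rm loc}(B^+)$. This proves the claim. Lemma~\ref{lem:jets} also shows that $W(\Sigma)\not\equiv0$ almost surely.

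\smallskip\noindent{\bf Step 2:} random polynomials.
Let $R$ be a non-zero random polynomial of bounded order and degree, with constant coefficients. Let $W$ be the Wronskian of all the monomials within these bounds. It is a non-zero isobaric polynomial. Replacing one of the monomials by $R$ in the determinant, we see that $R(\Sigma)\not\equiv0$, and that $W(\Sigma)/R(\Sigma)$ is a polynomial in the $\Sigma^{(l)}$ and the $R(\Sigma)^{(l)}/R(\Sigma)$. Hence $[1/R(\Sigma)]=o(d^k)$.

\smallskip\noindent{\bf Step 3:} exponential coefficients.
Discard the terms with $b_\beta=0$. The Wronskian of the terms of~\eqref{eq:E} equals $R(\Sigma)\prod_\beta b_\beta e^{a_\beta\xi}$ for some polynomial $R$. The part of highest weight of $R$ is the Wronskian of the $P_\beta$, so $R\ne0$. By Step~2, $E\not\equiv0$.

Replacing the term of index $\beta$ by $E$ in the determinant shows that $b_\beta e^{a_\beta\xi}R(\Sigma)/E$ is a polynomial in the $\Sigma^{(l)}$ and the $E^{(l)}/E$. Put $U=\max_\beta\log\abs{b_\beta e^{a_\beta\xi}}$. We obtain $[e^U/E]=o(d^k)$, and clearly $[E/e^U]=O(k)$. So $(\log\abs E-U)\circ G$ is $o(d^k)$ in $L^1(B)$. Since $U$ is subharmonic, the result follows from Green's formula.
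\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The statement at infinity}
We use Nevanlinna theory~\cite{hayman-book} on a region $\{\abs t\ge r_0\}$, where the usual results hold up to $O(\log r)$. Put $w_r(t)=\log^+(r/\abs t)$.

Let $x_1,\dots,x_n$ be meromorphic at $t=\infty$, with poles of orders $e_j\ge1$. Put $y_j=\psi_j(x_j)$ and $m_j=y_j^*\mu_{f_j}$. The functional equation gives
\[T(r,y_j)\asymp\int w_r\,dm_j\asymp r^{\rho_j},\qquad\rho_j=e_j\frac{\log d_j}{\log\abs{\lambda_j}}.\]
Assume that all the $\rho_j$ are equal to the same $\rho$. Let $\sm$ be the differential field of meromorphic functions on a punctured neighborhood of $\infty$ whose characteristic is $o(r^\rho)$.

\begin{thm}\label{thm:infinity}
If no two of the pairs $(\psi_j,x_j)$ are related, then $y_1,\dots,y_n$ are differentially independent over $\sm$.
\end{thm}

Write $x_j=c_j\tau_j^{e_j}$ with $\tau_j\sim t$, and put $\Phi_j(s)=\psi_j(c_js^{e_j})$, so that $y_j=\Phi_j(\tau_j)$. Call $i$ and $j$ \emph{mates} if $\Phi_i$ and $\Phi_j$ are algebraically dependent. In each class of mates choose an index $i$, and replace every $y_j$ in the class by $\Phi_i(\tau_j)$. This does not change the differential transcendence degree. Two mates with $\tau_i=\tau_j$ would be related. So we may assume that \emph{distinct mates share the same $f$ and $\psi$, and satisfy $0\not\equiv x_j-x_i=o(x_i)$}.

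Let $\kappa_j$ be an $e_j$-th root of $\lambda_j$, and write $r=\alpha_j(r)\kappa_j^{M_j}$ with $\abs{\alpha_j(r)}\asymp1$. Consider a sequence of radii along which each $\alpha_j(r)$ converges to some $\alpha_j$. In the coordinate $\zeta=t/r$, the measure $r^{-\rho}m_j$ then converges to a positive multiple of the pullback $m_j^\infty$ of $\mu_{f_j}$ by $\Phi_j(\alpha_j\zeta)$.

\begin{lem}\label{lem:macro}
If $i$ and $j$ are not mates, then $m_i^\infty$ and $m_j^\infty$ are mutually singular.
\end{lem}

\begin{proof}
Suppose not. By Proposition~\ref{prop:singular}, the functions $\Phi_i(\alpha_i\zeta)$ and $\Phi_j(\alpha_j\zeta)$ are algebraically dependent, and the two measures are proportional on $\cc$. So both $\kappa_i$ and $\kappa_j$ multiply $m_i^\infty$ by a constant. By Theorem~\ref{thm:levin} they generate a discrete subgroup of $\cc^*$.

The convergent sequence $\alpha_j(r)/\alpha_i(r)$ lies in this subgroup, so it is eventually constant. Thus $\alpha_i\kappa_i^M=\alpha_j\kappa_j^{M'}$ for some $M,M'\ge0$. Applying $f_i^M$ and $f_j^{M'}$ shows that $\Phi_i$ and $\Phi_j$ are algebraically dependent, a contradiction.
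\end{proof}

\subsection{Typical points}
Fix an index $i$, and drop it from $f,\psi,\lambda,d,e$. Let $t$ be a random point with law proportional to $w_rm_i$. Then $\abs t/r$ is tight in $(0,1)$. Put
\[x=x_i(t),\qquad\gamma=1/\norm{\psi'(x)},\qquad z_k=\psi(x/\lambda^k).\]
Near $t$ we use the coordinate $\xi=(x_i-x)/\gamma$, and we write $D_K=\{\abs\xi<K\}$.

Let $V$ be a disk centered at $0$ on which $\psi$ is injective. Let $M$ be the least integer such that $x_i$ maps $\{r_0\le\abs t\le r\}$ into $\frac12\lambda^MV$. Then $\abs\lambda^M\asymp r^e$ and $d^M\asymp r^\rho$.

The law of $(z_0,\dots,z_M)$ has a density with respect to $\hat\mu$ which depends only on $z_M$. These densities have at most a logarithmic singularity at $\psi(0)$, and they form a relatively compact family in $L^1(\mu)$. Hence events of small $\hat\mu$-measure have uniformly small probability. Furthermore
\begin{equation}\label{eq:gamma}
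\log\gamma=M\log\abs\lambda-\log\norm{(f^M)'(z_M)}+O(1).
\end{equation}
In particular $\gamma=o(\abs x)$ in probability, so $\xi$ is a coordinate on each $D_K$.

\begin{lem}\label{lem:typical}
\begin{enumerate}
\item As $r\to\infty$, the functions $\xi\mapsto\psi((x+\gamma\xi)/\lambda^k)$, $k\ge0$, converge in law, up to rotation, to the leaf $(u_k)$ of a $\hat\mu$-random past.
\item Given $K$ and $\e$, there are a constant $C$ and events $\mathcal E_r$ of probability at least $1-\e$ such that, for large $r$ and every positive measure $\nu$,
\[\mathbb E\big[\mathbf 1_{\mathcal E_r}\,\nu(D_K)\big]\le Cr^{-\rho}\int w_r\,d\nu.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By mixing, $(z_k)$ converges in law to a $\hat\mu$-random past. Continue $(z_0,\dots,z_M)$ to a random past. For an $\e$-chart with $\e$ small, both $k$ and $M$ are regular with probability close to $1$.

Let $\varphi$ be the branch from $z_k$ to $z_M$. Then $\lambda^M(\psi|_V)^{-1}\circ\varphi$ is a univalent inverse branch of $\psi(\cdot/\lambda^k)$ near $\overline B$, and it sends $z_k$ to $x$. By \S\ref{subs:leaves}, it agrees in the coordinate $\xi$ with $G_k$, up to a rotation and an error which tends to $0$. Taking $k$ large and $\e$ small gives the claim.

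(2) By (1), the mass $m_i(D_{4K})$ is tight. Let $\mathcal E_r$ be the event that this mass is at most some $C'$, that $\gamma/\abs x$ is small, and that $\abs t/r$ lies in a suitable compact subset of $(0,1)$.

Fix a point $a$. Among the $t\in\mathcal E_r$ with $a\in D_K(t)$, choose $t_0$ whose $\gamma$ is at least half the supremum. All these $t$ lie in $D_{4K}(t_0)$, so they form a set of $m_i$-mass at most $C'$. Now apply Fubini's theorem.
\end{proof}

We say that $j$ is \emph{attached} to $i$ at $t$ if $j$ is a mate of $i$ and $\abs{x_j(t)-x_i(t)}\le\gamma$. In particular $i$ is attached to itself.

\begin{prop}\label{prop:dichotomy}
There is a sequence $r\to\infty$ along which the following holds in probability, for all $i,j$ and $K$. If $j$ is attached to $i$, then $(x_j-x_i)/\gamma\to0$ on $D_K$. Otherwise $m_j(D_K)\to0$.
\end{prop}

\begin{proof}
We choose radii suited to the mates, and then extract so that the $\alpha_j(r)$ converge.

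\smallskip\noindent{\bf Step 1:} $j$ is not a mate of $i$.
By Lemma~\ref{lem:macro}, for every $\eta>0$ there is a compact set which carries all but $\eta$ of $m_i^\infty$ in the unit disk, and which has a closed neighborhood $U$ with $m_j^\infty(U)\le\eta$. Apply Lemma~\ref{lem:typical}(2) to the restriction of $m_j$ to $rU$, and let $\eta\to0$.

\smallskip\noindent{\bf Step 2:} $j\neq i$ is a mate of $i$.
Put $\delta=x_j-x_i$. Then $\abs\delta\asymp\abs t^{e'}$ for some integer $e'<e$. By~\eqref{eq:gamma} and the central limit theorem, the probability that $\log(\abs\delta/\gamma)$ lies in a given bounded interval tends to $0$. This settles the attached case. On the remaining event, $\abs\delta/\gamma\to\infty$.

Seen in the coordinate $z_M$, the displacement $\delta$ has size $\asymp e^{-\ell}$, where $\ell=(e-e')\log r$. For each integer $q$, Lemma~\ref{lem:islands}(3) gives a chart $B_q$ and a function $\beta_q$ of upper mean at most $4^{-q}$. Take a branch $\varphi$ of size $\asymp e^{a_q-\ell}$, where $a_q$ is a large constant. Its island lifts to a domain $G(B_q)$ in $\{r/q\le\abs t\le r\}$, where $x_i\circ G=\lambda^M(\psi|_V)^{-1}\circ\varphi$.

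On $B_q$, the measures $G^*m_i$ and $G^*m_j$ are the same multiple of $\mu$ and of $\sigma^*\mu$ respectively, where
\[\sigma=(x_i\circ G)^{-1}\circ(x_j\circ G).\]
For fixed $q$, these maps $\sigma$ lie in a compact family $\mathcal F_q$ which does not contain the identity. We choose $a_q$ so large that $\mathcal F_q$ is too close to the identity to contain a symmetry (Theorem~\ref{thm:levin}). By Proposition~\ref{prop:singular}, $\sigma^*\mu$ and $\mu$ are mutually singular on $B_q$ for every $\sigma\in\mathcal F_q$.

The set of $\log r$ with $\beta_q(\ell-a_q)>2^{-q}$ has upper density at most $2^{-q}$, and there are finitely many pairs of mates. So we can choose $r\to\infty$ such that, for every large $q$ and every pair, eventually $\beta_q(\ell-a_q)\le2^{-q}$. Then $t$ lies in one of the domains $G(B_q)$ with a probability which is close to $1$ when $q$ is large.

Fix $q$ and $\eta>0$. By compactness of $\mathcal F_q$ there is $s>0$ with the following property. For each $\sigma\in\mathcal F_q$ there is a compact set $F\subset B_q$ with $\mu(B_q\setminus F)\le\eta$, whose $s$-neighborhood $F^s$ has $\sigma^*\mu$-measure at most $\eta$.

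By Lemma~\ref{lem:islands}(1), the union of the sets $G(B_q\setminus F)$ has $m_i$-mass $O(\eta r^\rho)$, and the union of the sets $G(F^s)$ has $m_j$-mass $O(\eta r^\rho)$. If $t\in G(F)$ and $\abs\delta/\gamma$ is large, then $D_K\subset G(F^s)$. We conclude by Lemma~\ref{lem:typical}(2), letting $\eta\to0$ and then $q\to\infty$.
\end{proof}

From now on $r$ belongs to this sequence.

\subsection{Counting zeros}
Put $s_{j,l}=(S\psi_j)^{(l)}(x_j)$. The poles of $s_{j,l}$ have bounded order and lie in $\crit(y_j)$. By the lemma on the logarithmic derivative, its proximity function $m(r,s_{j,l})$ is $O(\log r)$.

For $I\subset\{1,\dots,n\}$, let $\mathcal R_I$ be the polynomial ring over $\sm$ in the variables $s_{j,l}$ with $j\in I$ and $l\ge0$. It is a differential ring, and each of its elements defines a meromorphic function.

Let $\ell_j(a)$ be the radius of the smallest disk centered at $a$ of $m_j$-mass $1$. Put $\ell_I=\min_{j\in I}\ell_j$ and $\ell_*=\min_{1\le j\le n}\ell_j$, with $\ell_\emptyset=\infty$. The next proposition says that the zeros and poles of an element of $\mathcal R_I$ lie where the finest scale belongs to an index in $I$.

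\begin{prop}\label{prop:count}
Let $R\in\mathcal R_I$ be a non-zero polynomial. Then $R$ is not the zero function, and for every sequence $C_r\to\infty$,
\[\int_{\{\ell_I>C_r\ell_*\}}w_r\,\abs{\dv R}=o(r^\rho).\]
\end{prop}

\begin{proof}
We argue by induction on $\abs I$. The case $I=\emptyset$ follows from the definition of $\sm$. We are free to pass to subsequences.

\smallskip\noindent{\bf Step 1:} the shape of $R$ near a typical point.
Fix $i\in I$. We work on the event that the indices of $I$ attached to $i$ form a given set $A$. Suppose that $R$ only involves orders $l\le L$. List the $x_j$, $j\in A$, each repeated $L+1$ times, and let $\Delta_q$ be the divided difference of $S\psi$ at the first $q+1$ terms of this list.

By Hermite interpolation, the $\Delta_q$ and the $s_{j,l}$ with $j\in A$, $l\le L$ differ by an invertible linear substitution over $\sm$. So we can write
\[R=\sum_\beta R_\beta\Delta^\beta,\qquad 0\neq R_\beta\in\mathcal R_{I\setminus A},\]
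where the sum is over a non-empty set of distinct monomials.

By Lemma~\ref{lem:typical}(1) and Proposition~\ref{prop:dichotomy}, $\gamma^{q+2}\Delta_q$ converges to $\Sigma^{(q)}/q!$ away from the poles of $\Sigma$. Hence $R_\beta\Delta^\beta=c_\beta P_{\beta,r}$, where $c_\beta$ is $R_\beta$ times a non-zero constant, and the $P_{\beta,r}$ converge to distinct monomials $P_\beta(\Sigma)$. These limits are not identically zero, by Proposition~\ref{prop:leaf}.

For $j\in I\setminus A$ we have $m_j(D_K)\to0$ for every $K$, while $m_i$ converges to $u_0^*\mu$. So $\ell_{I\setminus A}/\ell_*\to\infty$ on $D_K$. The induction hypothesis and Lemma~\ref{lem:typical}(2) then give:
\begin{equation}\label{eq:nozero}
\parbox{0.82\textwidth}{a given non-zero element of $\mathcal R_{I\setminus A}$ has no zero and no pole in $D_K$, with probability tending to $1$.}
\end{equation}

The function $R_\beta\Delta^\beta/(R_{\beta'}\Delta^{\beta'})$ has characteristic $O(r^\rho)$. By Lemma~\ref{lem:typical}(2), its spherical area on $D_K$ is tight. A sequence of meromorphic functions with locally bounded area has a subsequence converging outside a discrete set. The same therefore holds for $h=c_\beta/c_{\beta'}$. By~\eqref{eq:nozero} and the maximum principle applied to $h$ and $1/h$, the convergence is in fact locally uniform. The limit is $0$, $\infty$, or an entire function without zeros.

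Consider the last case. The second derivative of $R_\beta/R_{\beta'}$ with respect to $x_i$ is a quotient of elements of $\mathcal R_{I\setminus A}$. By~\eqref{eq:nozero} and Hurwitz's theorem, the second derivative of the limit has no zeros or vanishes identically. A theorem of Hayman~\cite{hayman} states that an entire function $h$ such that $hh''$ has no zeros is of the form $be^{a\xi}$. So the limit has this form, possibly with $a=0$.

By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and assume that all these random objects converge almost surely. Dividing by a dominant coefficient $c_{\beta_0}$, we find that $R/c_{\beta_0}$ converges, away from the poles of $\Sigma$, to a function $E$ of the form~\eqref{eq:E}. By Proposition~\ref{prop:leaf}, $E\not\equiv0$, and hence $R\not\equiv0$. The number of poles of $R$ in $D_K$ stays bounded. So the argument principle gives
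\begin{equation}\label{eq:div}
\dv R\longrightarrow\dv E\quad\text{weakly, in the coordinate }\xi.
\end{equation}

\smallskip\noindent{\bf Step 2:} selection of windows.
Fix a small $\e>0$ and an $\e$-chart for each class of mates. A \emph{window} of index $i$ and level $k$ is a component $\Omega$ of the preimage of $B$ under $\psi_i(x_i/\lambda_i^k)$, on which this map is univalent onto $B$. Let $\theta_\Omega$ be the pullback of $\theta$ to $\Omega$. The mass $m_i(\Omega)=d_i^k\mu_{f_i}(B)$ is at least $1$ when $k$ is large.

By~\eqref{eq:div} and Proposition~\ref{prop:leaf}, we can fix a large $k$ with the following property. For each $i\in I$ and all large $r$, with probability $1-O(\e)$ the point $t$ lies in a window $\Omega$ such that $\theta_\Omega(t)>1-\e$ and
\begin{equation}\label{eq:window}
\int\theta_\Omega\,\dv R\ge-\e d_i^k.
\end{equation}
Here and below, the constants in $O(\e)$ depend neither on $\e$ nor on $k$. By Egorov's theorem, we may also require that the convergences in Lemma~\ref{lem:typical}(1) and Proposition~\ref{prop:dichotomy} hold uniformly at these points $t$, and that $\abs t/r$ stays in a compact subset of $(0,1)$. Call the resulting windows \emph{good}.

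On a good window of index $i$, we have $\ell_j\asymp\diam\Omega$ if $j$ is attached to $i$, and $\ell_j\ge\diam\Omega$ otherwise. So there is $C$, independent of $r$, such that
\begin{equation}\label{eq:scale}
\ell_I\le C\ell_*\quad\text{on every good window.}
\end{equation}
Keep only the good windows whose index is the smallest among the indices of $I$ attached to it. Let $\Theta$ be the sum of the corresponding $\theta_\Omega$.

For large $r$ these functions have disjoint supports. Indeed, suppose that two supports meet, for windows $\Omega$ and $\Omega'$ of indices $i$ and $j$, with $\diam\Omega'\le\diam\Omega$. Then $\Omega'$ lies in a fixed $D_K$ around $\Omega$ and $m_j(\Omega')\ge1$, so $j$ is attached to $i$. Since $x_j-x_i=o(\gamma)$, both windows come from the same component of the preimage of $B$ under $\psi(\cdot/\lambda^k)$. They therefore have the same attached indices, so $i=j$ and $\Omega=\Omega'$. Thus $0\le\Theta\le1$.

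A window of index $j$ attached to $i$ coincides asymptotically with a window of index $i$ of the same mass. Hence
\[\int w_r(1-\Theta)\,dm_j=O(\e)r^\rho\quad\text{for every }j\in I.\]

Next we use~\eqref{eq:crit} twice. In the coordinate $z_M$, it gives
\[\int w_r\crit(y_j)=(b_j+o(1))\int w_r\,dm_j,\qquad b_j=b(f_j).\]
If $k$ was chosen large enough, it also gives $\int\theta_\Omega\crit(y_j)\ge(b_j-\e)\int\theta_\Omega\,dm_j$ on each retained window to which $j$ is attached. The other retained windows carry a negligible part of $m_j$. Finally, $w_r$ varies by $o(1)$ on each window. Subtracting, we get
\begin{equation}\label{eq:critout}
\int w_r(1-\Theta)\crit(y_j)=O(\e)r^\rho\quad\text{for every }j\in I.
\end{equation}

\smallskip\noindent{\bf Step 3:} the conservation law.
Write $\dv R=Z-P$, where $Z$ and $P$ are the divisors of zeros and of poles. Up to the poles of the coefficients of $R$, which contribute $o(r^\rho)$, the divisor $P$ is bounded by a fixed multiple of $\sum_{j\in I}\crit(y_j)$. So~\eqref{eq:critout} gives $\int w_r(1-\Theta)P=O(\e)r^\rho$.

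Since $m(r,R)=o(r^\rho)$, the first main theorem gives $\int w_r(Z-P)\le o(r^\rho)$. On the other hand, summing~\eqref{eq:window} over the retained windows gives $\int w_r\Theta\,(Z-P)\ge-O(\e)r^\rho$. Therefore
\[\int w_r(1-\Theta)Z\le\int w_r(1-\Theta)P+O(\e)r^\rho=O(\e)r^\rho.\]
By~\eqref{eq:scale}, $\Theta$ vanishes on $\{\ell_I>C_r\ell_*\}$ for large $r$. As $\e$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:infinity}]
By Proposition~\ref{prop:count}, all the $s_{j,l}$ are algebraically independent over $\sm$. So $s_{1,0},\dots,s_{n,0}$ are differentially independent over $\sm$. They belong to the differential field generated by $y_1,\dots,y_n$ over $\sm$, which therefore has differential transcendence degree $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a relation. Restrict it to an irreducible curve through a very general point of $X$, with a very general tangent direction. The relation remains non-trivial. The $x_j$ remain non-constant, and so do those of the countably many functions $x_i^a/x_j^b$ which were non-constant. Hence no two pairs become related, and we may assume that $X$ is a smooth projective curve. We may also assume that there is no relation for any proper subset of the indices.

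Choose a pole of $x_1$, and a local parameter $1/t$ at this pole. Let $\rho>0$ be the largest order of the functions $\psi_j(x_j)$ at $t=\infty$, and let $I$ be the set of indices for which it is attained. The field $\sm$ contains $\cc(X)$ and all the $\psi_j^{(l)}(x_j)$ with $j\notin I$.

By Theorem~\ref{thm:infinity}, the $\psi_j^{(l)}(x_j)$ with $j\in I$ are algebraically independent over $\sm$. View the relation as a polynomial in these functions. All its coefficients must vanish, and this gives a non-trivial relation for the indices outside $I$. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Let $h$ be the number of classes. In the coordinates of one class, $X$ projects into an irreducible monomial curve and $\Psi(X)$ projects into an irreducible algebraic curve. So the Zariski closure of $\Psi(X)$ lies in a product of $h$ irreducible curves.

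Theorem~\ref{thm:main}, applied to one index from each class, shows that this closure has dimension $h$. Hence it is the whole product. Finally, $X$ lies in a product of $h$ irreducible monomial curves, and it equals this product exactly when $\dim X=h$.
\end{proof}

\end{document}
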